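# Spontaneous unmixing near monotone shear flows: inviscid damping has no rate in Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near every smooth monotone shear flow in a periodic channel, for the Euler equation and for the $\beta$-plane equation, we construct arbitrarily small smooth perturbations that first damp at almost the linear rate and then unmix. At a prescribed late time, their velocity and vorticity return to their initial values, up to an arbitrarily small relative error in $L^2$. Hence no algebraic damping estimate holds on any Sobolev ball. For Couette flow on $\mathbb T\times\mathbb R$ there is no uniform decay at all, and a generic smooth perturbation violates any prescribed rate.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Omega=\mathbb T\times I$. A perturbation $u$ of the shear flow $(U(y),0)$ on the $\beta$-plane satisfies
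$$
\partial_t\omega+U\partial_x\omega+u\cdot\nabla\omega+bu_2=0,\qquad \partial_t\overline{u_1}=\overline{\omega u_2}. \tag{1.1}
$$
Here $b=\beta-U''$, $\omega=\partial_xu_2-\partial_yu_1$, $\operatorname{div}u=0$, and $u_2=0$ on the walls. A bar denotes the average over the periodic variables. The second equation is the averaged momentum equation, which fixes the circulation. The Euler equation is the case $\beta=0$. We consider two settings:

* **Channel:** $I=[-1,1]$, $U\in C^\infty(I)$, $U'>0$, and $\beta\in\mathbb R$.
* **Cylinder:** $I=\mathbb R$, $U=y$, and $\beta=0$.

We use the classical global well-posedness of (1.1) for $u\in H^s$, $s\ge3$. This includes uniqueness in $L^\infty_tH^s$, continuous dependence, and bounds on finite time intervals that depend only on the norm of the datum. An unmarked norm is an $L^2$ norm.

### 1.1 Previous results

For the linearized equation, Sobolev regularity gives Orr's rates
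$$
\|u(t)-\bar u(t)\|\lesssim t^{-1},\qquad \|u_2(t)\|\lesssim t^{-2}. \tag{1.2}
$$
For spectrally stable monotone flows this is due to Wei–Zhang–Zhao [16] when $\beta=0$, and to Wei–Zhang–Zhu [17] for all $\beta$. The authors of [17] suggested that their method might shed light on the nonlinear problem.

For the nonlinear equation, (1.2) is known for small *Gevrey* perturbations. Bedrossian–Masmoudi [2] proved it for Couette flow. Ionescu–Jia [9] and Masmoudi–Zhao [12] treated stable monotone flows. Wang–Zhang–Zhu [15] treated Couette flow with $\beta\ne0$, and He–Iyer–Zhao [8] allowed vorticity that vanishes to infinite order at the walls.

The negative results in the periodic setting are of two kinds.

* Steady states and travelling waves near Couette flow obstruct damping for velocity perturbations in $H^s$ with $s<5/2$ (Lin–Zeng [10], Castro–Lear [3]).
* Just below Gevrey class 2, Deng–Masmoudi [4] proved inflation of a very high Sobolev norm of the vorticity. Deng–Zillinger [5] studied a linearized model. For Vlasov–Poisson, Bedrossian [1] constructed long echo chains, and Luo [11] recently obtained infinite-time norm growth. In [5] and [11] the velocity or electric field still converges.

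Guo–Luo [7] prove damping and non-damping results in non-periodic domains, where the mechanism is different. To my knowledge, no previous result rules out even the full rates (1.2) for small periodic perturbations in high Sobolev spaces.

### 1.2 New results

**Theorem 1 (unmixing).** *In either setting, let $s\in\mathbb N$ and $0<\delta<1$. For every sufficiently large $T$ there is a smooth solution of (1.1), with $\omega(0)$ compactly supported in the interior of $\Omega$, such that*
$$
\|u(0)\|_{H^s}\le\delta,\qquad \|u(0)\|\ge T^{-\delta}, \tag{1.3}
$$
$$
\|u(t)\|\le \frac{T^{\delta}\,\|u(0)\|}{1+\min(t,T-t)}\qquad(0\le t\le T), \tag{1.4}
$$
*and*
$$
\begin{gathered}
\|u(T)-u(0)\|\le\delta\|u(0)\|,\qquad \|\omega(T)-\omega(0)\|\le\delta\|\omega(0)\|,\\
\|u_2(T)\|\ge(1-\delta)\|u(0)\|.
\end{gathered} \tag{1.5}
$$
*On the cylinder, or if $b$ vanishes near the walls, $\omega(0)$ is supported in a compact subset of the interior that does not depend on $T$.*

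In particular, an estimate $\|u_2(t)\|\le Ct^{-c}$ with $c>0$ cannot hold uniformly on any ball about $0$ in any $H^s$. This applies to every monotone flow and every $\beta$.

On the cylinder, the size of the datum need not shrink as $T$ grows.

**Theorem 2 (no uniform decay).** *On the cylinder, let $s\in\mathbb N$, $R>0$ and $0<\delta<1$. For every sufficiently large $T$ there is a smooth solution with compactly supported vorticity that satisfies (1.4), (1.5) and*
$$
\|(1-\Delta)^{s/2}u(0)\|\le R,\qquad \|u(0)\|\ge(1-\delta)2^{-s/2}R .
$$

On this ball one always has $\|u_2(0)\|\le2^{-s/2}R$. So the supremum of $\|u_2(T)\|$ over the ball is asymptotically at least as large as it is at time zero.

**Theorem 3 (generic data have no rate).** *On the cylinder, let $s\in\{3,4,\dots,\infty\}$, and let $\varphi(t)>0$ tend to $0$ as $t\to\infty$. For a dense $G_\delta$ set of divergence-free data in $H^s$,*
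$$
\limsup_{t\to\infty}\frac{\|u_2(t)\|}{\varphi(t)}=\infty .
$$

The supports in Theorem 2 grow with $T$, and the data in Theorem 3 are not subject to a weighted decay condition. I do not prove that some individual small smooth solution has $\|u_2(t)\|\not\to0$. The theorems exclude quantitative damping, and leave open convergence without a rate.

### 1.3 The idea

Couette flow shears the vorticity $\cos x$ into $\cos(x-ty)$. Suppose that at time $T/2$ each particle is displaced vertically by $-4x/T$ for $|x|<\pi/2$, extended with period $\pi$. This displacement acts as a Fresnel lens: a particle starting at $x_0$ arrives at $-x_0$ at time $T$, and $\cos x$ reappears.

This is an extreme form of the classical echo [6, 14]. We show that the fluid can build the lens itself, through the echo chains studied in [2, 4, 5]. There are two new ingredients.

1. We smooth the lens using a Blaschke factor. Its one-sided Fourier support eliminates all unwanted echoes at leading order. It also lets us cancel them explicitly at every higher order.
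2. We prove a shadowing theorem with only polynomial loss in $T$, although the initial value problem amplifies errors faster than any polynomial. It rests on the positivity of a version of the index form from geometric hydrodynamics (see, for example, [13]).

## 2. Reduction to one proposition

Fix $0<2\gamma_0\le\gamma_1\le1/4$. All asymptotic notation refers to $T\to\infty$. Put
$$
\Lambda=\lceil T^{\gamma_0}\rceil,\quad \varepsilon=T^{-\gamma_1},\quad S=T/\Lambda,\quad M=\varepsilon T,\quad d(t)=1+\min(t,T-t).
$$
Then
$$
\varepsilon+M/S+1/M+\Lambda^2/T\lesssim1/\Lambda . \tag{2.1}
$$

We magnify space by $\Lambda$. If $\tilde u$ solves (1.1) on $\mathbb T\times\Lambda I$ with coefficients $\Lambda U(y/\Lambda)$ and $\Lambda^{-1}b(y/\Lambda)$, then
$$
u(t,x,y)=\Lambda^{-1}\tilde u(t,\Lambda x,\Lambda y) \tag{2.2}
$$
solves the original problem. From now on $I,U,b$ denote the magnified objects. The cylinder problem is unchanged. In both settings,
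$$
U'\ge c>0,\qquad |(\Lambda\partial_y)^jU'|+\Lambda|(\Lambda\partial_y)^jb|\le C_j .
$$

Let $\ell=\Lambda/2$ in the channel. On the cylinder, allow any $\ell\in[\Lambda/2,T]$. Fix $r_0\in(0,1)$ and nonzero $\chi_0,\chi_1\in C_c^\infty((-1,1);[0,1])$, with $\chi_0=1$ near $\operatorname{supp}\chi_1$. Set
$$
\chi(y)=\chi_0(y/\ell),\qquad r(y)=r_0\chi_1(y/\ell).
$$

**Proposition 4.** *For each $s$ and all large $T$, the magnified problem has a smooth solution such that*
$$
\|u(0)-2\varepsilon\chi\sin x\,\mathbf e_2\|_{H^s}+\|u(T)-2\varepsilon r\sin x\,\mathbf e_2\|+\big|\|\omega(T)\|-\|\omega(0)\|\big|=o(\varepsilon\sqrt\ell),
$$
$$
\|u(t)\|\le T^{\gamma_1+o(1)}\varepsilon\sqrt\ell/d(t)\qquad(0\le t\le T).
$$
*The initial vorticity has compact support in the interior. On the cylinder this support lies in $|y|\le\ell+\Lambda$. If the original $b$ vanishes near the walls, it lies at distance $\gtrsim\Lambda$ from them.*

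**Proof of Theorems 1 and 2.** Take $\gamma_1=\delta/4$ and $\gamma_0=\gamma_1/(2s+2)$. Then (1.4) holds. Integration by parts gives
$$
\int\omega(T)\chi\cos x=2\pi\varepsilon\int r\chi\,dy+o(\varepsilon\ell).
$$
Since $\|\omega(T)\|/\|\omega(0)\|\to1$, it follows that
$$
\frac{\|\omega(T)-\omega(0)\|^2}{\|\omega(0)\|^2}\longrightarrow2-2r_0\frac{\int\chi_1}{\int\chi_0^2}.
$$
Thus (1.5) holds if $r_0\chi_1$ and $\chi_0$ are close enough to $1$ in $L^2(-1,1)$.

For Theorem 1, take $\ell=\Lambda/2$ and apply (2.2), which preserves (1.4) and (1.5). The resulting datum has $\|u(0)\|\simeq\varepsilon/\Lambda$ and $\|u(0)\|_{H^s}\lesssim\varepsilon\Lambda^{s-1}$. This gives (1.3).

For Theorem 2, do not rescale, and take $\ell=c\varepsilon^{-2}$. Then $\|u(0)\|^2\to4\pi c\int\chi_0^2$ and $\|(1-\Delta)^{s/2}u(0)\|/\|u(0)\|\to2^{s/2}$. Choose $c$ accordingly. ∎

**Proof of Theorem 3.** Let $\mathcal O_n$ be the set of data for which $\|u_2(t)\|>n\varphi(t)$ at some time $t>n$. This set is open, so by Baire's theorem it suffices to prove that it is dense.

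Fix a datum $u_0$ and a ball about $0$ in a Sobolev norm of finite order. Since $\varphi\to0$, Theorem 2 gives $T>n$ and a solution $v$, with $v(0)$ in that ball, such that $\|v_2(T)\|>n\varphi(T)$. Let $u^Y$ be the solution with datum $u_0+v(0,x,y-Y)$.

The Galilean translates $u^Y(t,x+tY,y+Y)$ solve (1.1) and are bounded in $L^\infty([0,T];H^3)$. Their data converge weakly to $v(0)$ as $Y\to\infty$. By local compactness and uniqueness, they converge weakly to $v(t)$ at each $t\le T$. Therefore $\liminf_{Y\to\infty}\|u_2^Y(T)\|\ge\|v_2(T)\|$, and $u^Y(0)\in\mathcal O_n$ for large $Y$. ∎

## 3. Shadowing

Let $\mathcal H$ be the space of divergence-free $L^2$ fields tangent to the walls, and let $\mathbb P$ be the projection onto it. Write $v^\perp=(-v_2,v_1)$. Each $v\in\mathcal H$ has the form
$$
v=\overline{v_1}\,\mathbf e_1+\nabla^\perp\partial_x^{-1}v_2,\qquad \partial_x^{-1}v_2\in H_0^1 .
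$$
For vorticity of bounded support, (1.1) reads
$$
\mathcal N(u):=\partial_tu+\mathbb P\big[\omega(U\mathbf e_1+u)^\perp+b(\partial_x^{-1}u_2)\mathbf e_2\big]=0 .
$$

Consider a family, indexed by $T$, of continuous and piecewise smooth maps $u^*:[0,T]\to\mathcal H\cap H^\infty$. Assume that $\omega^*=\operatorname{curl}u^*$ and $\overline{u_1^*}$ are supported in $|y|\le\ell$. Put $a=U\mathbf e_1+u^*$ and $D_t=\partial_t+a\cdot\nabla$. We assume the following for a fixed $\lambda>0$.

* **(S1)** $\lambda\le\partial_ya_1\le1/\lambda$, $\ \|u^*(t)\|_{C^3}\le T^4$, and $\int_0^Td(t)\|\partial_xa_2\|_\infty\,dt\le1/\lambda$.
* **(S2)** $\|\omega^*\|_\infty+\int_0^Td(t)\big(\|\partial_xa_1\|_\infty^2+\|D_t\omega^*\|_\infty^2\big)dt=o(1)$.
* **(S3)** Along every trajectory of $a$, and for every $h\in H_0^1(0,T)$,
$$
\int_0^T\Big(\frac{\dot h^2}{\partial_ya_1}+\partial_xa_2\,h^2\Big)dt\ge\lambda\int_0^T\dot h^2\,dt .
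$$

**Theorem 5.** *For each $s\ge4$ there is $N=N(s,\lambda)$ with the following property. If $\sup_t\|\mathcal N(u^*)\|_{H^3}\le T^{-N}$ and $T$ is large, then there is a smooth exact solution $u$ with*
$$
\|u(0)-u^*(0)\|_{H^s}+\sup_{t\le T}\|u(t)-u^*(t)\|_{H^1}\le T^{-10}.
$$
*Its initial vorticity has the support properties stated in Proposition 4.*

**Proof.** In this proof, exponents $C$ depend only on $\lambda$. With $v=u-u^*$ and $w=\operatorname{curl}v$, the equation is
$$
Lv=-\mathcal N(u^*)-\mathbb P(wv^\perp),
$$
where
$$
Lv=\partial_tv+\mathbb P(wa^\perp)+Av,\qquad Av=\mathbb P\big[\omega^*v^\perp+b(\partial_x^{-1}v_2)\mathbf e_2\big].
$$
The operator $A$ is antisymmetric on $\mathcal H$ and has norm $o(1)$. The formal adjoint of $L$ is
$$
L^*\xi=-\eta-A\xi,\qquad \eta:=D_t\xi-\xi\cdot\nabla a .
$$

**Step 1: an estimate for the adjoint.** Let $\xi$ be a test field. This means that it is smooth in space, Lipschitz in time, divergence-free, tangent to the walls, of bounded support, and zero at $t=0$ and $t=T$. We claim that, in space-time $L^2$ norms,
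$$
\|\xi\|\le CT\|L^*\xi\|. \tag{3.1}
$$
The field $\eta$ is also divergence-free and tangent to the walls, so $\int_\Omega\xi^\perp\cdot\eta=0$. Since $\operatorname{div}a=0$, direct differentiation gives
$$
\xi^\perp\cdot\eta=D_t(\xi_1\xi_2)-2\xi_2\eta_1-\partial_ya_1\,\xi_2^2-\partial_xa_2\,\xi_1^2 . \tag{3.2}
$$
Put $X=\|D_t\xi_1\|$. Integrating along trajectories from the nearer endpoint gives
$$
\|\xi_1(t)\|_{L^2(\Omega)}^2\le d(t)X^2. \tag{3.3}
$$
By (S2) and (3.3),
$$
\|\partial_ya_1\,\xi_2-D_t\xi_1\|=\|\eta_1+\partial_xa_1\,\xi_1\|\le\|\eta\|+o(1)X .
$$
Integrate (3.2), use this bound to replace $\xi_2$ by $D_t\xi_1/\partial_ya_1$, and apply (S3). We obtain
$$
\lambda X^2\le C(X+\|\eta\|)\big(\|\eta\|+o(1)X\big).
$$
Hence $X+\|\xi_2\|\le C\|\eta\|$.

Next multiply (3.2) by $\omega^*$ and integrate. The first term becomes $-\iint D_t\omega^*\,\xi_1\xi_2$. By (S1), (S2) and (3.3), every term is $o(1)\|\eta\|^2$. Also
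$$
\Big|\iint b\,(\partial_x^{-1}\xi_2)\,\eta_2\Big|\le\|b\|_\infty\|\xi_2\|\|\eta\|=o(1)\|\eta\|^2 .
$$
Thus $|(A\xi,\eta)|=o(1)\|\eta\|^2$, and so $\|\eta\|\le2\|L^*\xi\|$. Together with (3.3), this proves (3.1).

**Step 2: a right inverse.** If $z=(z_1,z_2)$ is a tangent vector transported by the flow of $a$, the logarithmic derivative of $|z_1|/d+|z_2|$ is bounded in absolute value by
$$
C/d+d\,|\partial_xa_1|^2+d\,|\partial_xa_2| .
$$
So the flow maps have first derivatives bounded by $T^C$. Differentiating once more and using (S1) gives such a bound for their second derivatives. Since $\overline{a_2}=0$, (S1) also shows that vertical displacements are bounded.

Let $\mathcal S(t,t')$ be the propagator of $L-A$. It is the adjoint of the push-forward of vector fields from time $t$ to time $t'$. Hence $\mathcal S$ has norm at most $T^C$ on $\mathcal H$, and $\mathcal S^*$ has norm at most $T^C$ on $\mathcal H\cap H^1$.

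By (3.1) and the Riesz representation theorem, each $F\in L^2(0,T;\mathcal H)$ determines a weak solution $v_F$ of $Lv_F=F$. It is linear in $F$ and satisfies $\|v_F\|\le CT\|F\|$. Testing against transported fields gives Duhamel's formula
$$
v_F(t)=\mathcal S(t,t')v_F(t')+\int_{t'}^t\mathcal S(t,t'')(F-Av_F)(t'')\,dt''.
$$
Averaging in $t'$ yields $\sup_t\|v_F(t)\|\le T^C\|F\|$.

**Step 3: making the initial value smooth.** Let $B$ be a large constant. Choose a cutoff $\zeta(y)$ as follows.

* On the cylinder, or if $b$ vanishes near the walls, let $\omega^*$ and $b$ be supported in $|y|\le\ell'$, with $[-\ell'-4c\Lambda,\ell'+4c\Lambda]\subset I$. On the cylinder take $\ell'=\ell$ and $c=1/4$. Let $\zeta=1$ for $|y|\le\ell'+2c\Lambda$, and $\zeta=0$ for $|y|\ge\ell'+3c\Lambda$.
* Otherwise, let $\zeta$ vanish within distance $T^{-B}$ of the walls and equal $1$ beyond distance $2T^{-B}$.

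Let $Qf=\zeta\,\mathfrak m*(\zeta f)$, where $\mathfrak m$ is an even mollifier at scale $T^{-B}$. Define
$$
\Pi v=(Q\overline{v_1})\mathbf e_1+\nabla^\perp Q\partial_x^{-1}v_2 .
$$
We claim that, with $C$ independent of $B$,
$$
\|A\mathcal S(t,0)(1-\Pi)\|_{\mathcal H\to\mathcal H}\le T^{C-B/2}. \tag{3.4}
$$
Take $\xi\in\mathcal H$ of norm one and set $z=\mathcal S(t,0)^*A\xi$. Since $\operatorname{curl}A\xi=\xi\cdot\nabla\omega^*+b\xi_2$, we have $\|z\|_{H^1}\le T^C$. With $\psi=\partial_x^{-1}v_2$,
$$
((1-\Pi)v,z)=(\overline{v_1},(1-Q)\overline{z_1})-((1-Q)\psi,\operatorname{curl}z).
$$
Split $(1-Q)f=(1-\zeta^2)f+\zeta(\zeta f-\mathfrak m*(\zeta f))$. The second part has norm $\lesssim T^{-B}\|\nabla(\zeta f)\|$.

For the first choice of $\zeta$, the field $A\xi$ is curl-free and has zero $x$-average in $|y|>\ell'$. It therefore decays exponentially there. So $z$ is exponentially small in $\Lambda$, in $H^1$ of the set where $\zeta\ne1$.

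For the second choice, Hardy's inequality gives $\|(1-Q)\psi\|\lesssim T^{-B}\|v\|$. The embedding $H^1(I)\subset L^\infty$ gives $\|(1-Q)\overline{z_1}\|\lesssim T^{-B/2}\|z\|_{H^1}$. This proves (3.4) in both cases.

The field $v_F-\mathcal S(t,0)(1-\Pi)v_F(0)$ has initial value $\Pi v_F(0)$. It solves $Lv=F-\mathcal EF$, where $\|\mathcal E\|\le1/2$ on $L^2(0,T;\mathcal H)$ if $B=B(\lambda)$ is large. Replacing $F$ by $(1-\mathcal E)^{-1}F$, we obtain a linear map $\mathcal R$ into smooth divergence-free fields supported in $\operatorname{supp}\zeta$, such that
$$
\begin{gathered}
\|\mathcal RF\|_{H^j}\le T^{C_j}\|F\|,\\
Lv=F,\quad v(0)=\mathcal RF\quad\Longrightarrow\quad\sup_t\|v(t)\|\le T^C\|F\| .
\end{gathered} \tag{3.5}
$$

**Step 4: the nonlinear problem.** Put $\rho=T^{-N/2}$. Let $\mathcal B$ be the closed $H^s$ ball of radius $\rho^{3/2}$ in the space of divergence-free fields supported in $\operatorname{supp}\zeta$. For $v_0\in\mathcal B$, let $u=u^*+v$ be the exact solution with datum $u^*(0)+v_0$. Define
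$$
n(t)=\sup_{t'\le t}\big(\|v(t')\|+\|w(t')\|_\infty\big),\qquad F=-\mathcal N(u^*)-\phi(n/\rho)\,\mathbb P(wv^\perp).
$$
Here $\phi$ is continuous with values in $[0,1]$, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Then $\|F(t)\|\le5\rho^2$. For large $N$, (3.5) shows that $v_0\mapsto\mathcal RF$ is a continuous compact map of $\mathcal B$ into itself. By Schauder's theorem it has a fixed point, and this fixed point is smooth.

For the fixed point, $Lv=F$ as long as $n(t)\le\rho$. On that interval (3.5) gives $\|v\|\le T^C\rho^2$. Moreover,
$$
(\partial_t+(a+v)\cdot\nabla)w=-v\cdot\nabla\omega^*-bv_2-\operatorname{curl}\mathcal N(u^*).
$$
For $2\le p\le\infty$ this implies
$$
\|w(t)\|_{L^p}\le T^C\Big(\rho^{3/2}+\sup_{t'\le t}\|v(t')\|_{L^p}\Big).
$$
Apply this successively with $p=2,4,\infty$, using
$$
\|v\|_{L^4}\lesssim\|v\|+\|w\|,\qquad \|v\|_\infty\lesssim\|v\|+\|w\|_{L^4}.
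$$
We get $\|v\|_{H^1}+\|w\|_\infty\le T^C\rho^{3/2}<\rho/2$. By continuity, $n(t)\le\rho$ on all of $[0,T]$. The theorem follows for large $N$. ∎

## 4. The approximate solution for $S\le t\le T-S$

### 4.1 Notation

For a function $X$ of time, angular variables and $y$, write $X\prec\rho$ if
$$
|\partial X|\le T^{o(1)}\rho
$$
for each fixed product $\partial$ of angular derivatives and $\Lambda\partial_y$. Write $X\prec_1\rho$ if the same bound holds for $\int\sup|\partial X|\,dt$.

For a family indexed by frequencies $p$, the notation $X_p\prec\rho_p$ also requires decay faster than every power of $|p|$. Thus $X\prec\rho$ is equivalent to the same statement about its Fourier coefficients. We use $O_\prec$ for remainders in this sense.

Fix a large integer $J$. A quantity is *negligible* if it is $\prec T^C\Lambda^{-J}$ with $C$ independent of $J$.

We need a local approximate inverse of $\Delta$. For $k^2+\xi^2\ge1$,
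$$
\Delta\big(\phi(y) e^{i(kx+\xi U)}\big)=-e^{i(kx+\xi U)}(D-E)\phi,
$$
where
$$
D=k^2+U'^2\xi^2,\qquad E=\partial_y^2+2i\xi U'\partial_y+i\xi U''.
$$
Put
$$
\mathcal G_{k,\xi}=-\sum_{j<J}(D^{-1}E)^jD^{-1}.
$$
Each factor $D^{-1}E$ gains $1/\Lambda$. So $\mathcal G_{k,\xi}$ inverts $-(D-E)$ up to a negligible error, and it preserves supports. If $h\prec\rho$, then
$$
\mathcal G_{k,\xi}h=-h/D+O_\prec(\rho\Lambda^{-1}\langle\xi\rangle^{-2}). \tag{4.1}
$$

### 4.2 The two-scale equation

Introduce the angles $\alpha=x-tU(y)$ and $\sigma=TU(y)$, and treat them as independent variables. For $p=(k,n)\in\mathbb Z^2$, put
$$
e_p=e^{i(k\alpha+n\sigma)},\quad \xi_p=nT-kt,\quad t_p=nT/k,\quad |p|=\max(|k|,|n|).
$$
In physical variables, $e_p=e^{i(kx+\xi_pU)}$. Call $p$ *resonant* if $k\ne0$ and its critical time $t_p$ lies in $(0,T)$. Let $\mathcal P=\{0<|p|\le\Lambda/2\}$. We use two elementary facts.

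* **(F1)** If $p\in\mathcal P$ is resonant, then $t_p\in[2S,T-2S]$. Otherwise $|\xi_p|\ge S$ on $[S,T-S]$.
* **(F2)** If $p=(k,n)$ and $q=(k',n')$ lie in $\mathcal P$ and $p\wedge q:=kn'-nk'\ne0$, then $|\xi_p|+|\xi_q|\ge2S$. Distinct critical times of frequencies in $\mathcal P$ differ by at least $4T/\Lambda^2$.

Fact (F2) follows from $k\xi_q-k'\xi_p=T\,p\wedge q$.

A *control* is a pair $(h,V)$ consisting of functions $h_p(t,y)$, $p\in\mathcal P$, and a real function $V(t,y)$. They are supported in $|y|\le\ell$, and $h_{-p}$ is the complex conjugate of $h_p$. The control has *size $\rho$* if
$$
h_p\prec\rho\langle\xi_p\rangle,\qquad V\prec\rho .
$$
It defines a stream function
$$
\phi=\phi_0+\sum_{p\in\mathcal P}\phi_pe_p,\qquad \partial_y\phi_0=V,\qquad \phi_p=\mathcal G_{k,\xi_p}h_p .
$$
For a control of size $\rho$ we have $\phi_p\prec\rho/\langle\xi_p\rangle$, and hence $\phi-\phi_0\prec_1\rho$.

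Write $\{A,B\}=A_\alpha B_\sigma-A_\sigma B_\alpha$. Let $f(t,\alpha,\sigma,y)$ solve
$$
\partial_tf+U'\{\phi,f\}+T^{-1}(\phi_\alpha f_y-\phi_yf_\alpha)+M^{-1}b\phi_\alpha=0,\qquad f(S)=2\chi\cos\alpha . \tag{4.2}
$$
Then $\omega=\varepsilon f$ solves the vorticity equation exactly, with velocity $\nabla^\perp\psi$ and $\psi=T^{-1}\phi$.

Averaging (4.2) gives $f_0=\partial_yW$, where
$$
W=-T^{-1}\int_S^t\overline{\phi_\alpha f}\,dt'.
$$
Consequently, when $f\prec1$, the error $\Delta\psi-\omega$ is negligible provided that the residuals
$$
R_p=Mf_p-h_p\quad(p\in\mathcal P),\qquad R_0=MW-V \tag{4.3}
$$
are negligible. We now construct such a control.

### 4.3 Kicks and the lens

Let $\kappa=\sum\kappa_p(y)e_p\prec\rho$ be real and contain only resonant frequencies. The *kick* $\kappa$ is the time-independent control
$$
h_p=-k^2\kappa_p/\pi\quad(p\in\mathcal P),\qquad V=0.
$$
It has size $\rho$. By (4.1),
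$$
U'\phi_p=\kappa_p\,\partial_tH_p+O_\prec(\rho\Lambda^{-1}\langle\xi_p\rangle^{-2}),\qquad H_p=\tfrac12+\tfrac1\pi\arctan\big(U'(y)(t-t_p)\big). \tag{4.4}
$$
Note that $H_p-\mathbf 1_{t>t_p}=O(\langle t-t_p\rangle^{-1})$, also after applying powers of $\Lambda\partial_y$.

Let $\theta=2\alpha+\sigma$. Define
$$
g(\theta,y)=-2\arg(1+re^{i\theta}),\qquad \Gamma=e^{ig}=e^{-i\theta}\,\frac{e^{i\theta}+r}{1+re^{i\theta}} .
$$
The properties we need are
$$
\Gamma=re^{-i\theta}+\sum_{j\ge0}\Gamma_je^{ij\theta},\qquad g_\theta\ge-\frac{2r_0}{1+r_0}>-1 . \tag{4.5}
$$
The function $g$ is odd in $\theta$. Let $G$ be its primitive in $\theta$ with mean zero. All frequencies of $G$ have critical time $T/2$, and we write $H$ for their common function $H_p$.

The *lens* is the kick $G$. Its leading-order effect is
$$
f^0=2\chi\cos(\alpha+Hg),\qquad \partial_tf^0+H_t\{G,f^0\}=0 .
$$
Up to $O_\prec(1/S)$, the function $f^0$ equals $2\chi\cos\alpha$ for $t\le T/2-S$ and $2\chi\cos(\alpha+g)$ for $t\ge T/2+S$.

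By (4.5), the frequencies of $\cos(\alpha+g)$ are $\pm(1+2j,j)$ with $j\ge-1$. For $j\ge0$ their critical times are less than $T/2$. For $j=-1$ the critical time is $T$. Also, $f^0$ never contains a multiple of $(2,1)$. Every other resonant $p\in\mathcal P$ has $|t_p-T/2|\ge S$. Therefore
$$
f_p^0(t_p)\prec1/S\qquad\text{for resonant }p\in\mathcal P. \tag{4.6}
$$

Call a control *admissible* if it differs from the lens by a control of size $1/\Lambda$, and its components with $n\ne0$ are supported within a bounded distance of $\operatorname{supp}r$.

For such a control, the characteristics of (4.2) move by $o(1)$ in $y$. So the components of $f$ with $n\ne0$ are also supported within a bounded distance of $\operatorname{supp}r$, where $\chi=1$.

For $p\in\mathcal P$, define $f_p^\flat=f_p-f_p(t_p)$ if $p$ is resonant, and $f_p^\flat=f_p$ otherwise.

**Lemma 6.** *For an admissible control, $f-f^0\prec1/\Lambda$, and $(Mf^\flat,MW)$ has size $1/\Lambda$. If two admissible controls differ by size $\rho$, the corresponding differences satisfy $\tilde f\prec\rho$, and $(M\tilde f^\flat,M\tilde W)$ has size $\rho/\Lambda$.*

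**Proof.** In the variables $(\alpha,\sigma,y/\Lambda)$, the vector field in (4.2) is $H_t\{G,\cdot\}$ plus a field that is $\prec_11/\Lambda$. Each of its derivatives is bounded in $L^1_tL^\infty$, uniformly in $T$. Its flow therefore has bounded derivatives of every order. Duhamel's formula gives $f-f^0\prec1/\Lambda$ and $\tilde f\prec\rho$. It follows that $MW\prec\varepsilon$ and $M\tilde W\prec\varepsilon\rho$.

Where $|\xi_p|\ge S$, the bound $Mf_p^\flat\prec\langle\xi_p\rangle/\Lambda$ follows from $f\prec1$ and (2.1). By (F1), it remains to treat resonant $p$ on the interval $|\xi_p|\le S$. There,
$$
\partial_tf_p=U'\sum_{q\in\mathcal P}(q\wedge p)\phi_qf_{p-q}-ikM^{-1}b\phi_p+O_\prec(1/T).
$$
By (F2), every nonzero term of the sum has $|\xi_q|\ge S$. Hence the sum is $\prec1/S$. Integrating from $t_p$ gives
$$
Mf_p^\flat\prec(M/S)\langle\xi_p\rangle+1/\Lambda,
$$
as required. The same computation applies to differences, with an extra factor $\rho$. ∎

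### 4.4 Cancelling the unwanted echoes

**Lemma 7.** *Let $c_p(y)\prec\rho\le1/\Lambda$ be given for resonant $p\in\mathcal P$. Assume that these are the coefficients of a real function supported within a bounded distance of $\operatorname{supp}r$. There is a kick $\kappa\prec\rho$, with no larger support in $y$, whose addition to any admissible control changes $f_p(t_p)$ by $c_p+O_\prec(\rho/\Lambda)$.*

**Proof.** Use the coordinates $(\alpha,\theta)$, in which the bracket has the same form. The frequency $p$ becomes $(k-2n,n)$. Put $\mathcal T_cF=F(\alpha+cg,\theta)$.

By (4.4), Lemma 6 and Duhamel's formula, the change in $f$ caused by a kick $\kappa\prec\rho$ is
$$
\tilde f(t)=-\sum_q\int_S^t\partial_tH_q(t')\,\mathcal T_{H(t)-H(t')}\{\kappa_qe_q,f^0(t')\}\,dt'+O_\prec(\rho/\Lambda).
$$
We take the $p$-th coefficient at $t=t_p$. By (F2), the transitions $H_q$ belonging to distinct critical times may be replaced by step functions. The error is $O_\prec(\rho\Lambda^2/T)$. Coincident times are handled as follows.

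* If $t_q=T/2$, then $\mathcal T_c$ commutes with $\{\kappa_qe_q,\cdot\}$. Up to the same error, the term is $-H(t)\{\kappa_qe_q,f^0(t)\}$. It has only the $\alpha$-frequencies $\pm1$.
* If $t_p=T/2$, then $p$ has $\alpha$-frequency zero, and $\mathcal T_c$ does not change this coefficient.
* If $t_q=t_p\ne T/2$, the leading term has no $p$-th coefficient, because $q\wedge p=0$.

So it suffices to solve the following equations. For $t_p\le T/2$,
$$
c_p=-\sum_{t_q<t_p}\{\kappa_qe_q,2\cos\alpha\}_p. \tag{4.7}
$$
For $t_p>T/2$,
$$
c_p=-\sum_{t_q<T/2}\big(\mathcal T_1\{\kappa_qe_q,2\cos\alpha\}\big)_p-\sum_{T/2\le t_q<t_p}\{\kappa_qe_q,\,e^{i\alpha}\Gamma+e^{-i\alpha}\Gamma^{-1}\}_p . \tag{4.8}
$$
We solve them pointwise in $y$ for all resonant frequencies, extending $c_p$ by zero. Truncating the solution to $\mathcal P$ then causes an error smaller than every power of $T$. By reality it suffices to consider $n>0$.

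In the original labels $p=(k,n)$, equation (4.7) is
$$
c_{(k,n)}=n\,\kappa_{(k+1,n)},\qquad k\ge2n.
$$
This determines all kicks with $t_q<T/2$. Move their contribution to the left of (4.8), and call the resulting coefficients $c_p'$. They satisfy $c'_p\prec\rho$.

The remaining equations have $(\alpha,\theta)$-frequencies $(-m,n)$ with $n>m\ge1$. The critical time of such a frequency is $T/(2-m/n)$, which increases with $m/n$. Write the remaining kicks as
$$
\sum_{m\ge1}e^{i(1-m)\alpha}K_m(\theta)+\text{complex conjugate},
$$
where $K_m$ contains only frequencies $n'\ge m$. By (4.5), $\Gamma$ has frequencies $\ge-1$ and $\Gamma^{-1}$ has frequencies $\le1$. There are three possible contributions to $(-m,n)$.

* The pairing of $K_{m+2}$ with $\Gamma$ requires $n'\le n+1$. Then $(m+1)/n'>m/n$, so the kick comes after $t_p$ and does not occur in (4.8).
* A conjugate term can contribute only for $m=1$, and then only to $\theta$-frequencies $\le0$.
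* The pairing of $K_m$ with $\Gamma^{-1}$ requires $n'\ge n-1$. Then $(m-1)/n'<m/n$, so all these terms occur in (4.8).

Only the last case remains, and
$$
-\{e^{i(1-m)\alpha}K_m,e^{-i\alpha}\Gamma^{-1}\}=-ie^{-im\alpha}\,\Gamma^{-m}\partial_\theta(\Gamma^{m-1}K_m).
$$
Let $C_m=\sum_{n>m}c'_{(2n-m,n)}e^{in\theta}$. The function $\Gamma^mC_m$ has only positive frequencies, so it has a periodic primitive. Thus
$$
K_m=i\,\Gamma^{1-m}\partial_\theta^{-1}(\Gamma^mC_m)
$$
solves the equation. We discard its frequencies below $m$. This affects only output frequencies $\le m$, on which there is no condition.

Finally, derivatives of $\Gamma^{\pm m}$ grow polynomially in $m$, whereas $C_m$ decays rapidly in $m$. Hence $\kappa\prec\rho$. ∎

**Lemma 8.** *There is an admissible control whose residuals (4.3) are negligible.*

**Proof.** Put $c_p=R_p(t_p)/M$ for resonant $p$, and $c_p=0$ otherwise. Say that the *defect is $\rho$* if $c_p\prec\rho$ and the pair $((R_p-Mc_p)_p,R_0)$ has size $\rho$. By (4.6), Lemma 6 and (2.1), the lens has defect $1/\Lambda$.

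Suppose that an admissible control has defect $\rho\le1/\Lambda$. First add $((R_p-Mc_p)_p,R_0)$ to the control. By Lemma 6, the new $c_p$ is still $\prec\rho$, while the new pair has size $\rho/\Lambda$.

Next add the kick given by Lemma 7 for the new values $-c_p$. It changes $h_p/M$ by $O_\prec(\rho/M)$, so $c_p$ becomes $\prec\rho/\Lambda$. The kick is time-independent and has only resonant frequencies. It therefore affects the pair only through $f$ and $W$, and by Lemma 6 the pair still has size $\rho/\Lambda$.

The control remains admissible, and its defect is now $\rho/\Lambda$. Repeat this $J$ times. ∎

## 5. The first and last time intervals

Let $t_*\in\{0,T\}$, $\tau=t_*-t$, and $Z=x+\tau U(y)$. We continue the approximate solution from $\tau=\tau_0$ to $\tau=0$. Here $\tau_0=S$ if $t_*=T$, and $\tau_0=-S$ if $t_*=0$.

With $[A,B]=A_ZB_y-A_yB_Z$, the vorticity equation and the physical gradient are
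$$
\partial_\tau\omega=[\psi,\omega]+b\psi_Z,\qquad \nabla=(\partial_Z,\partial_y+\tau U'\partial_Z).
$$
Near time $T$ the fine stripes of vorticity are displaced by many wavelengths, so we make their phase an unknown. We seek
$$
\omega=F(\tau,Z,\sigma,y),\qquad \psi=\Psi(\tau,Z,y)+T^{-2}P(\tau,Z,\sigma,y),
$$
evaluated at $\sigma=T\Theta$, where $\Theta=U+\vartheta(\tau,Z,y)$.

The unknown is a triple $(F,\vartheta,V)$, supported in $|y|\le\ell$, with $V=V(\tau,y)$ and $\overline F=V_y$. It has *size $\rho$* if
$$
F\prec\rho,\qquad \vartheta\prec\rho/\langle\tau\rangle,\qquad V\prec\rho/\langle\tau\rangle .
$$

**The stream function.** Consider a triple of size $\varepsilon$, and let $F^\circ$ be the $\sigma$-average of $F$. Define
$$
\Psi=\Psi_0+\sum_{k\ne0}(\mathcal G_{k,k\tau}F_k^\circ)e^{ikZ},\qquad \partial_y\Psi_0=V .
$$
The physical Laplacian of $T^{-2}P$ is
$$
|\nabla\Theta|^2P_{\sigma\sigma}+T^{-1}(2\nabla\Theta\cdot\nabla P_\sigma+\Delta\Theta\,P_\sigma)+T^{-2}\Delta P=:(\mathcal L_0+\mathcal L_1)P,
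$$
where $\mathcal L_0=U'^2\partial_\sigma^2$. The coefficients of $\mathcal L_1$ are independent of $\sigma$ and are $\prec\varepsilon+\langle\tau\rangle/T\lesssim1/\Lambda$. Set
$$
P=\sum_{j<J}(-\mathcal L_0^{-1}\mathcal L_1)^j\mathcal L_0^{-1}(F-F^\circ).
$$
Then $\Delta\psi-\omega$ is negligible. The vertical velocity is
$$
Y=\Psi_Z+T^{-2}P_Z+T^{-1}\Theta_ZP_\sigma .
$$
These definitions give
$$
P\prec\varepsilon,\qquad \Psi_Z,\ Y\prec\varepsilon\langle\tau\rangle^{-2},\qquad \Psi_y,\ \Theta_Z,\ TY_\sigma\prec\varepsilon\langle\tau\rangle^{-1}. \tag{5.1}
$$

**The evolution.** By the chain rule, the vorticity equation follows from the first two equations of the system
$$
\begin{aligned}
\vartheta_\tau&=U'\Psi_Z+[\Psi,\vartheta],\\
F_\tau&=[\Psi,F]+T^{-2}[P,F]+T^{-1}\big(P_\sigma[\Theta,F]-F_\sigma[\Theta,P]\big)+bY,\\
V_\tau&=\overline{YF}.
\end{aligned} \tag{5.2}
$$
Integration by parts in $Z$ and $\sigma$ shows that the average of the second right-hand side is $\partial_y\overline{YF}$. So Picard iteration preserves the relation $\overline F=V_y$.

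At $\tau_0$ we prescribe $\vartheta=0$, and
$$
(F,V)=\begin{cases}\big(\varepsilon f(T-S,Z-\sigma,\sigma,y),\ \varepsilon W(T-S)\big),&t_*=T,\\ (2\varepsilon\chi\cos Z,\ 0),&t_*=0.\end{cases}
$$
The vorticity then matches that of Section 4 exactly. Initially $V\prec\varepsilon/T$.

By (5.1), for a triple of size $\varepsilon$ the three right-hand sides of (5.2) are, respectively,
$$
U'\Psi_Z+O_\prec(\varepsilon^2\langle\tau\rangle^{-2}),\qquad O_\prec(\varepsilon\Lambda^{-1}\langle\tau\rangle^{-1}),\qquad O_\prec(\varepsilon^2\langle\tau\rangle^{-2}).
$$
We integrate from $\tau_0$ toward $0$. Hence the Picard map preserves size $\varepsilon$. It also preserves supports, since all the operators are local in $y$.

Apart from $U'\Psi_Z$, every term in (5.2) either contains $b$ or is at least quadratic in the triple. Therefore, if two triples differ by size $\rho$, the $F$ and $V$ components of their images differ by size $\rho/\Lambda$. The same holds for $\vartheta$, except for the term $U'\Psi_Z$, which depends only on $F$. Two iterations thus gain a factor $1/\Lambda$.

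Start with the constant extension of the data. After $2J+2$ iterations, (5.2) holds up to negligible errors, and
$$
F(\tau)-F(\tau_0)\prec\varepsilon/\Lambda,\qquad V\prec\varepsilon/\Lambda .
$$

**The endpoints.** For $t_*=0$, everything is independent of $\sigma$. By (4.1),
$$
\nabla^\perp\psi|_{t=0}=2\varepsilon\chi\sin x\,\mathbf e_2+O_\prec(\varepsilon/\Lambda). \tag{5.3}
$$
For $t_*=T$, Lemma 6 gives $F=2\varepsilon\chi\cos(\alpha+g)+O_\prec(\varepsilon/\Lambda)$, with $\alpha=Z-\sigma$ and $\theta=2Z-\sigma$. By (4.5), the $\sigma$-average of $e^{i\alpha}\Gamma$ is $re^{-iZ}$. Hence $F^\circ=2\varepsilon r\cos Z+O_\prec(\varepsilon/\Lambda)$, and
$$
\big\|\nabla^\perp\psi|_{t=T}-2\varepsilon r\sin x\,\mathbf e_2\big\|_\infty\le T^{o(1)}\varepsilon/\Lambda . \tag{5.4}
$$

## 6. Proof of Proposition 4

**Assembling the approximate solution.** Sections 4 and 5 give a vorticity $\omega$ that is continuous and piecewise smooth in $t\in[0,T]$, together with a velocity $\nabla^\perp\psi$. Both are supported in $|y|\le\ell$.

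The error in the vorticity equation and the error $\Delta\psi-\omega$ are negligible. Each physical derivative costs at most $T^{1+o(1)}$. So, by increasing $J$, we can make these errors smaller than any given power of $T$ in any given Sobolev norm. Below, "negligible" has this meaning.

The integral of $\omega$ vanishes at $t=0$. Its time derivative is negligible, because the equation is in divergence form. Subtract a negligible multiple $c(t)\chi$ from $\omega$ to obtain a function $\omega^*$ with integral zero.

Let $u^*\in\mathcal H$ have curl $\omega^*$ and satisfy $\overline{u_1^*}=0$ for $|y|\ge\ell$. By elliptic estimates, $u^*-\nabla^\perp\psi$ is negligible. The residual $\mathcal N(u^*)$ has negligible curl, and its $x$-average vanishes for $|y|\ge\ell$. It is therefore negligible as well.

**Estimates.** In the following bounds we suppress factors $T^{o(1)}$. On the two end intervals, Section 5 and in particular (5.1) give
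$$
|u^*|+|\partial_xu_1^*|\lesssim\varepsilon/d,\qquad |u_2^*|+|\partial_xu_2^*|\lesssim\varepsilon/d^2 . \tag{6.1}
$$
Here we used $\partial_xu_1^*=-\partial_yu_2^*$.

On the middle interval, the lens has $\phi_p\prec\langle\xi_p\rangle^{-2}$, and the rest of the control has $\phi_p\prec\Lambda^{-1}\langle\xi_p\rangle^{-1}$. Therefore
$$
|u^*|\lesssim\frac1T,\qquad \int_S^{T-S}\|u_2^*\|_\infty\,dt\lesssim\frac1T,\qquad |\partial_xu_1^*|\lesssim\frac1T\Big(\frac1{\langle t-T/2\rangle}+\frac1\Lambda\Big). \tag{6.2}
$$
Since $\partial_x\theta=2$, (4.4) and (6.1) also give
$$
\partial_xa_2=\mathbf 1_{[S,T-S]}\,\frac{4H_t}{TU'}\,g_\theta+\mathfrak r,\qquad \int_0^Td(t)\|\mathfrak r\|_\infty\,dt=o(1). \tag{6.3}
$$

**Conditions (S1) and (S2).** We have $\|\omega^*\|_\infty=o(1)$ and
$$
\partial_ya_1=U'-\omega^*+\partial_xa_2=U'+o(1).
$$
Also $D_t\omega^*=-bu_2^*$ up to a negligible error. Together with (6.1)–(6.3), these facts give (S1) and (S2).

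**Condition (S3).** Along any trajectory, $y$ changes by $o(1)$. So $U'$ and $\partial_ya_1$ both equal $\nu+o(1)$, where $\nu$ is the initial value of $U'$ on that trajectory. In particular,
$$
\int\frac{H_t}{U'}\,dt=\int\frac{dt}{\pi\big(1+U'^2(t-T/2)^2\big)}\le\frac1\nu+o(1).
$$
Every $h\in H_0^1(0,T)$ satisfies $h(t)^2\le\min(T/4,d(t))\int\dot h^2$. By (6.3) and the lower bound on $g_\theta$ in (4.5),
$$
\int_0^T\Big(\frac{\dot h^2}{\partial_ya_1}+\partial_xa_2\,h^2\Big)dt\ge\Big(\frac1\nu\Big(1-\frac{2r_0}{1+r_0}\Big)-o(1)\Big)\int_0^T\dot h^2\,dt .
$$
This proves (S3) for every fixed $r_0<1$.

**Conclusion.** The constant $\lambda$ depends only on the original shear flow and on $r_0$. It does not depend on $J$. We may assume $s\ge4$. Take $N=N(s,\lambda)$ from Theorem 5, then choose $J$, and finally let $T$ be large. Theorem 5 gives an exact solution $u$ within $T^{-10}$ of $u^*$, with the required initial support.

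The estimates for $u(0)$ and $u(T)$ follow from (5.3) and (5.4). The bound on $\|u(t)\|$ follows from (6.1) and (6.2), since $u^*$ is negligible outside $|y|\le\ell$. Finally, (1.1) gives
$$
\big|\|\omega(T)\|-\|\omega(0)\|\big|\le\|b\|_\infty\int_0^T\|u_2\|\,dt\le T^{o(1)}\varepsilon\sqrt\ell/\Lambda .
$$
This proves Proposition 4, and with it Theorems 1–3. ∎
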